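\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,fullpage,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\E}{\mathbb E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cJ}{\mathcal J}
\newcommand{\one}{\mathbf 1}
\renewcommand{\phi}{\varphi}
\DeclareMathOperator{\clique}{CLIQUE}
\DeclareMathOperator{\cl}{cl}

\begin{document}

\title[Negations in circuits for CLIQUE]{Polynomial-size circuits for CLIQUE need\\
$2\log n-(1+o(1))\log\log n$ negations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every polynomial-size circuit computing $\clique(n,\lfloor n/2\rfloor)$
has at least $2\log n-\log\log n-O(\log\log\log n)$ NOT gates. By a theorem of Fischer,
$2\log n+O(1)$ NOT gates suffice to simulate any circuit with polynomial overhead.
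The main ingredient is a lower bound of $2^{\Omega(w/\log^{25}w)}$ on the monotone circuit
size of a hypergraph independent set function with $w$ variables. It also gives
a monotone lower bound of $2^{n/\mathrm{polylog}\,n}$ for $n$-vertex CLIQUE, and one of
$2^{N/\mathrm{polylog}\,N}$ for an $N$-variable function in NP, for which the previous record
was $2^{N^{1/2-o(1)}}$.
\end{abstract}

\maketitle

\section{Introduction}

Circuits consist of AND and OR gates of fan-in two and NOT gates, and may use the constants
$0,1$. The size of a circuit is its number of gates. A circuit is monotone if it has no NOT gate.
The function $\clique(n,k)$ has $N=\binom n2$ variables and decides whether an $n$-vertex graph
has a clique with $k$ vertices. Logarithms are binary.

\subsection*{Previous results}
Fischer \cite{F75} showed that any circuit on $N$ variables can be simulated, with polynomial
overhead, using $\lceil\log(N+1)\rceil$ NOT gates. For CLIQUE this number is $2\log n+O(1)$.
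Proving that polynomial-size circuits for CLIQUE need more would therefore prove
$\mathrm{NP}\not\subseteq\mathrm{P/poly}$. The following lower bounds on the number of NOT
gates in polynomial-size circuits were known.
\begin{itemize}
\item Amano and Maruoka \cite{AM05} proved $\frac16\log\log n$ for $\clique(n,k)$ with
$k=(\log n)^{3\sqrt{\log n}}$.
\item Andrades \cite{A26} proved $\frac12\log n-\log\log n-O(1)$ for $k=\lfloor n/2\rfloor$.
The same paper announces, without proof, a bound of the form $(2-o(1))\log n$.
\item Karde\c s \cite{K26} proved $\log n-(4+\varepsilon)\log\log n$ for $k=\lceil n/2\rceil$,
and $\Omega(\sqrt{\log n}\log\log n)$ for the clique size of Amano and Maruoka. For a different
NP-complete monotone function on $N$ variables, the same paper proves
$\log N-(2+o(1))\log\log N$. Earlier, Jukna \cite{J04} had obtained $\log N-O(\log\log N)$
for a function with many outputs.
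\end{itemize}

\subsection*{New results}

\begin{theorem}\label{thm:main}
There is an absolute constant $C$ such that the following holds whenever $s\ge n\ge C$ and
$\min\{k,n-k\}\ge(\log s)^C$. Every circuit of size at most $s$ that computes $\clique(n,k)$
has at least
\[
2\log(n-k)-\log\log s-25\log\log\log s-C
\]
NOT gates. In particular, for each fixed $a$, every circuit of size at most $n^a$ for
$\clique(n,\lfloor n/2\rfloor)$ has at least
\[
2\log n-\log\log n-25\log\log\log n-O_a(1)
\]
NOT gates. The same holds for all $k$ with $(\log n)^{C+1}\le k\le 0.99n$.
\end{theorem}

This proves and sharpens the bound announced in \cite{A26}, and it covers the clique size of
Amano and Maruoka. In terms of the number of variables the bound is
$\log N-(1+o(1))\log\log N$. So it also improves on the bound $\log N-(2+o(1))\log\log N$ of
\cite{K26}, which to our knowledge was the best for any monotone function in NP.

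The coefficient $1$ of $\log\log N$ comes from a new lower bound for monotone circuits.

\begin{theorem}\label{thm:mono}
Let $w$ be sufficiently large and let $d=\lceil w/(\log w)^{25}\rceil$. The monotone function
$h:\{0,1\}^w\to\{0,1\}$ and the random inputs $X,Y\in\{0,1\}^w$ defined in
Section~\ref{sec:function} have the following properties.
\begin{enumerate}
\item[(i)] $\Pr[h(X)=0]\le2^{-d}$ and $\Pr[h(Y)=1]\le 2^{-d}$.
\item[(ii)] Every monotone circuit $g$ of size at most $s$ satisfies
$\E g(X)-\E g(Y)\le(2s+1)2^{-d}$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:mono}
Monotone circuits for $\clique(n,\lfloor n/2\rfloor)$ have size $2^{\Omega(n/\log^{25}n)}$.
There is a monotone function in NP on $N$ variables whose monotone circuits have size
$2^{\Omega(N/\log^{26}N)}$.
\end{corollary}

Both exponents are optimal up to the logarithmic factors. For CLIQUE, the line of work begun by
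Razborov \cite{R85} and Alon and Boppana \cite{AB87} had reached $2^{\Omega(\sqrt n)}$. That bound
follows from Rao's theorem on matchings \cite{R26}; see \cite[Section 5]{A26}. For a function in NP
the record was $2^{N^{1/2-o(1)}}$, due to Cavalar, Kumar and Rossman \cite{CKR22}; see
\cite{CFMSY26} for a recent account.

\subsection*{Outline and sources}
Theorem~\ref{thm:mono} is proved by Razborov's approximation method \cite{R85}, with
\emph{all monotone formulas of a given exponential size} as the approximators. The inputs $X$ and $Y$
are generated from sparse random sets.

In Section~\ref{sec:formula} we show that such a formula cannot
accept most $X$ and reject most $Y$, even if the densities of both random sets are raised to
constants. Strongly exponential lower bounds for monotone formulas were first proved by
Pitassi and Robere \cite{PR17}. We need an average-case bound that survives restrictions, and we
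prove one directly. The proof is in the spirit of the pattern matrix method \cite{S11} and of
degree lower bounds for parity constraints \cite{G01}. It uses a closure operation on expanders,
as in proof complexity \cite{AR01}.

Section~\ref{sec:compress} is the main step. Since the formula fails on one of the two sides at
constant density, the Park--Pham theorem \cite{PP24} gives a cheap cover for that side.
We branch on the cover and repeat. This halves the size of the formula with exponentially
small error at the original densities. The two sides play symmetric roles, as in \cite{BU99}.

Section~\ref{sec:neg} shows that the OR of $M$ disjoint copies of $h$ needs $\log M-3$ negations.
It combines the decomposition of Amano and Maruoka \cite{AM05}, the telescoping argument of
Andrades \cite{A26}, and Jukna's idea of using many copies of a small hard function \cite{J04}.
Section~\ref{sec:pack} packs $\Omega((n-k)^2/w)$ copies of $h$ into $\clique(n,k)$, using a
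construction of Alon, Moitra and Sudakov \cite{AMS13}.

The Park--Pham theorem is the only result beyond textbook estimates that we use without proof.

\section{The hard function}\label{sec:function}

A \emph{$\rho$-random} subset of a finite set $V$ contains each element independently with
probability $\rho$. We write $\mu_\rho(\cF)$ for the probability that it belongs to
$\cF\subseteq 2^V$. If $\cF$ is increasing (closed under taking supersets), then $\mu_\rho(\cF)$ is
nondecreasing in $\rho$. A \emph{$\kappa$-cover} of $\cF$ is a family $\cG\subseteq2^V$ such that
every member of $\cF$ contains a member of $\cG$, and
\[
\sum_{G\in\cG}\kappa^{|G|}\le\tfrac12 .
\]
In particular, the members of a $\kappa$-cover are nonempty.

\begin{theorem}[Park and Pham \cite{PP24}]\label{thm:PP}
There is an absolute constant $K\ge1$ with the following property. Let $\cF\subseteq2^V$ be
increasing, with $\cF\ne\emptyset,2^V$, and define $p_c$ by $\mu_{p_c}(\cF)=1/2$. Suppose that
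$\ell\ge2$ and that all minimal members of $\cF$ have size at most $\ell$. Then $\cF$ has a
$\kappa$-cover for every $0<\kappa\le p_c/(K\log\ell)$.
\end{theorem}

Throughout, $w$ is sufficiently large and $d=\lceil w/(\log w)^{25}\rceil$. Put
\begin{gather*}
\kappa=\frac1{10K\log w},\qquad \lambda=\frac\kappa4,\qquad p=\frac{\lambda^2}2,\qquad
L=4d\lambda^{-2d},\\
m=\left\lfloor\frac{p^6w}{64}\right\rfloor,\qquad
u=\left\lceil\frac{pm}2\right\rceil,\qquad
r=\left\lfloor\frac{m^2}{2\cdot10^4\,w}\right\rfloor .
\end{gather*}
Then $p=\Theta(\log^{-2}w)$, $m=\Theta(w/\log^{12}w)$ and $r=\Theta(w/\log^{24}w)$, while
$\log L=O(d\log\log w)=o(r)$. Hence
\begin{equation}\label{eq:params}
2\le u\le m\le w,\qquad p\le\tfrac15,\qquad d\le\min\{r,pm/8\},\qquad
4L\,2^{-r}\le2^{-d}\le\tfrac14 .
\end{equation}

\begin{lemma}\label{lem:cover}
Let $|V|\le w$ and let $\cF\subseteq2^V$ be increasing. If $\mu_\rho(\cF)<3/4$ for some
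$\rho\ge1/5$, then $\cF$ has a $\kappa$-cover.
\end{lemma}

\begin{proof}
Clearly $\cF\neq 2^V$, and if $\cF=\emptyset$ we take $\cG=\emptyset$. Otherwise, note that the union of two
independent $\frac1{10}$-random sets is $0.19$-random. Therefore
$1-(1-\mu_{1/10}(\cF))^2\le\mu_\rho(\cF)<3/4$. This gives $\mu_{1/10}(\cF)<1/2$, so $p_c>1/10$.
Apply Theorem~\ref{thm:PP} with $\ell=w$.
\end{proof}

Given sets $E_1,\dots,E_w\subseteq[m]$ and $J\subseteq[w]$, let $\partial J$ be the set of those
$i\in[m]$ that lie in $E_j$ for an odd number of $j\in J$. Note that
$\partial(J\triangle J')=\partial J\triangle\partial J'$.

\begin{lemma}\label{lem:hyper}
There are nonempty sets $E_1,\dots,E_w\subseteq[m]$, each of size at most $5$, such that:
\begin{enumerate}
\item[(a)] $|\partial J|\ge|J|$ for every $J\subseteq[w]$ with $|J|\le2r$;
\item[(b)] if $Z\subseteq[w]$ is $p$-random, then with probability at least $1-2^{-m}$, every
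$U\subseteq[m]$ with $|U|\ge u$ contains $E_j$ for some $j\in Z$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let each $E_j$ be the set of values of five uniform draws from $[m]$, all draws being independent.

Fix $J$ with $|J|=a\ge1$. If $\bigcup_{j\in J}E_j$ has fewer than $3a$ elements, then at least $2a$
of the $5a$ draws repeat an earlier one. This has probability at most
$2^{5a}(5a/m)^{2a}=(800a^2/m^2)^a$. Since $\binom wa\le(ew/a)^a$ and $2r\le m^2/(10^4w)$, the
probability that it happens for some $J$ with $1\le|J|\le2r$ is at most
\[
\sum_{a=1}^{2r}\left(\frac{800e\,wa}{m^2}\right)^a\le\sum_{a\ge1}4^{-a}=\frac13 .
\]
Suppose that the union has $v\ge3a$ elements, of which $v_1$ lie in $E_j$ for exactly one $j\in J$. Then
$v_1+2(v-v_1)\le5a$, so $|\partial J|\ge v_1\ge a$. Thus (a) fails with probability at most $1/3$.

Over the choice of both the sets $E_j$ and $Z$, the event in (b) fails with probability at most
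\[
2^m\bigl(1-p(p/2)^5\bigr)^w\le2^me^{-p^6w/32}\le2^me^{-2m}\le2^{-m-1}.
\]
By Markov's inequality, (b) fails with probability at most $1/2$. Some choice therefore
satisfies both (a) and (b).
\end{proof}

Fix such sets. For $U\subseteq[m]$ and $Z\subseteq[w]$ define $x(U),y(Z)\in\{0,1\}^w$ by
\[
x(U)_j=\one[E_j\subseteq U],\qquad y(Z)_j=\one[j\notin Z].
\]
Our function is
\[
h(z)=1\iff x(U)\le z\text{ for some }U\subseteq[m]\text{ with }|U|\ge u .
\]
In words, the hypergraph $\{E_j:z_j=0\}$ has an independent set of size $u$. The random inputs
are $X=x(U)$ and $Y=y(Z)$, where $U\subseteq[m]$ and $Z\subseteq[w]$ are $p$-random.

\begin{proof}[Proof of Theorem~\ref{thm:mono}(i)]
By Chernoff's bound, $\Pr[h(X)=0]\le\Pr[|U|<pm/2]\le e^{-pm/8}\le2^{-d}$. By
Lemma~\ref{lem:hyper}(b), $\Pr[h(Y)=1]\le2^{-m}\le2^{-d}$.
\end{proof}

In particular $h$ is not identically $1$, so $h(0)=0$.

For $S\subseteq[m]$ with $|S|\le r$, define
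\[
\cJ(S)=\{J\subseteq[w]:|J|\le2r,\ \partial J\subseteq S\},\qquad
\cl(S)=\bigcup_{J\in\cJ(S)}J .
\]
Clearly $\cl(S)\subseteq\cl(S')$ when $S\subseteq S'$.

\begin{lemma}\label{lem:closure}
If $|S|\le r$, then $|\cl(S)|\le2|S|$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:hyper}(a), every $J\in\cJ(S)$ has $|J|\le|S|\le r$. Hence $\cJ(S)$ is closed under
symmetric difference, that is, it is a vector space over $\mathbb F_2$. A uniformly random member
of it contains each element of $\cl(S)$ with probability $1/2$. So $|\cl(S)|/2\le|S|$.
\end{proof}

\section{Formulas at constant density}\label{sec:formula}

A monotone formula is a binary tree of AND and OR gates whose leaves are variables or constants.
Its \emph{length} is the number of leaves that are variables.

\begin{lemma}\label{lem:formula}
Let $S\subseteq[m]$ with $|S|\le r$, and let $\cl(S)\subseteq D\subseteq[w]$. Let $\phi$ be a monotone
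formula of length at most $2L$ that uses only variables $z_j$ with $j\notin D$. Then the increasing families
\[
\cA=\{U\subseteq[m]\setminus S:\phi(x(S\cup U))=1\},\qquad
\cB=\{Z\subseteq[w]\setminus D:\phi(y(Z))=0\}
\]
satisfy $\mu_{1/2}(\cA)+\mu_{1/5}(\cB)\le1+2^{-d}$.
\end{lemma}

\begin{proof}
In this proof $U\subseteq[m]\setminus S$ is $\frac12$-random, $Z\subseteq[w]\setminus D$ is
$\frac15$-random, and the two are independent. The letter $J$ ranges over the subsets of
$[w]\setminus D$ of size at most $r$. For $j\notin D$ put
\[
\sigma_j(U)=(-1)^{|E_j\setminus(S\cup U)|},\qquad
\tau_j(Z)=\begin{cases}-1&\text{if }j\in Z,\\ 1/4&\text{if }j\notin Z.\end{cases}
\]
Write $\sigma_J=\prod_{j\in J}\sigma_j$ and $\tau_J=\prod_{j\in J}\tau_j$.

The $\tau_j$ are independent, with mean $0$ and second moment $1/4$. So the functions
$2^{|J|}\tau_J$ are orthonormal. The functions $\sigma_J$ are orthonormal as well. Indeed, if $J\ne J'$, then
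$J\triangle J'$ is nonempty, has size at most $2r$, and is disjoint from $\cl(S)$. Hence
$\partial(J\triangle J')\not\subseteq S$, and
$\sigma_J\sigma_{J'}=(-1)^{|\partial(J\triangle J')\setminus(S\cup U)|}$ has mean $0$.

Define a signed measure on sets $\mathcal R$ of pairs $(U,Z)$ by
\[
W(\mathcal R)=\E\Bigl[\one_{\mathcal R}(U,Z)\sum_J\sigma_J(U)\tau_J(Z)\Bigr].
\]
For families $\cA',\cB'$ put $a_J(\cA')=\E[\one_{\cA'}\sigma_J]$ and
$b_J(\cB')=\E[\one_{\cB'}2^{|J|}\tau_J]$. The term indexed by $J$ contributes
$2^{-|J|}a_J(\cA')b_J(\cB')$ to $W(\cA'\times\cB')$. By Bessel's inequality,
\begin{equation}\label{eq:bessel}
\sum_Ja_J(\cA')^2\le\mu_{1/2}(\cA'),\qquad\sum_Jb_J(\cB')^2\le\mu_{1/5}(\cB').
\end{equation}

\emph{A lower bound on $W(\cA\times\cB)$.} Let $\alpha=\mu_{1/2}(\cA)$ and $\beta=\mu_{1/5}(\cB)$. We may
assume that $\alpha+\beta>1$, so that $(1-\alpha)(1-\beta)\le\alpha\beta$. The term $J=\emptyset$ contributes
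$\alpha\beta$. Applying Cauchy--Schwarz and \eqref{eq:bessel} to the other terms gives
\begin{equation}\label{eq:lower}
W(\cA\times\cB)\ge\alpha\beta-\tfrac12\sqrt{(\alpha-\alpha^2)(\beta-\beta^2)}\ge\tfrac12\alpha\beta .
\end{equation}

\emph{An upper bound.} We use the partition of Karchmer and Wigderson \cite{KW90}. Given
$(U,Z)\in\cA\times\cB$, walk down $\phi$ from the output. At an OR gate go to the first child that is $1$
on $x(S\cup U)$. At an AND gate go to the first child that is $0$ on $y(Z)$. Every node visited is $1$ on
$x(S\cup U)$ and $0$ on $y(Z)$. So the walk ends at a variable $z_j$ with $E_j\subseteq S\cup U$ and $j\in Z$.
Each step depends on only one of $U$ and $Z$, so the pairs that reach a given leaf form a rectangle
$\cA'\times\cB'$. This partitions $\cA\times\cB$ into at most $2L$ rectangles.

On the rectangle of a leaf labelled $z_j$ we have $\sigma_j\tau_j=-1$. Hence, for $j\notin J$ and $|J|<r$, the
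terms indexed by $J$ and $J\cup\{j\}$ cancel. By Cauchy--Schwarz and \eqref{eq:bessel},
\[
W(\cA'\times\cB')=2^{-r}\sum_{|J|=r,\ j\notin J}a_J(\cA')b_J(\cB')\le2^{-r}.
\]
Thus $W(\cA\times\cB)\le2L\,2^{-r}$. Together with \eqref{eq:lower} and \eqref{eq:params}, this gives
\[
\alpha+\beta-1\le\alpha\beta\le4L\,2^{-r}\le2^{-d}.\qedhere
\]
\end{proof}

\section{Compressing formulas}\label{sec:compress}

\begin{lemma}\label{lem:compress}
For every monotone formula $\phi$ of length at most $2L$ in $z_1,\dots,z_w$, there is a monotone formula
$\phi^*$ of length at most $L$ such that
\[
\Pr[\phi(X)=1,\ \phi^*(X)=0]\le2^{-d}\qquad\text{and}\qquad\Pr[\phi(Y)=0,\ \phi^*(Y)=1]\le2^{-d}.
\]
\end{lemma}

\begin{proof}
\emph{Step 1: a tree.} We build a rooted tree in which every node $v$ carries sets $S_v\subseteq[m]$ and
$T_v\subseteq[w]$. A node is \emph{live} if $|S_v|\le d$ and $|T_v|\le d$, and \emph{dead} otherwise. Dead
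nodes have no children. A live node also carries a formula $\phi_v$, obtained from $\phi$ by substituting
constants for the variables indexed by
\[
D_v=\cl(S_v)\cup T_v .
\]
At the root, $S_v$, $T_v$ and $D_v$ are empty and $\phi_v=\phi$.

Let $v$ be live. Let $\cA_v,\cB_v$ be the families that Lemma~\ref{lem:formula} associates with
$S_v,D_v,\phi_v$. By that lemma, $\mu_{1/2}(\cA_v)+\mu_{1/5}(\cB_v)\le5/4$. There are two cases.

If $\mu_{1/2}(\cA_v)<3/4$, call $v$ an \emph{OR node}. Use Lemma~\ref{lem:cover} to choose a
$\kappa$-cover $\cG_v$ of $\cA_v$. For each $G\in\cG_v$, create children with sets $(S_v\cup G,T_v)$ as follows.
\begin{itemize}
\item If $|S_v\cup G|>d$, create one child, which is dead.
\item Otherwise let $Q=\cl(S_v\cup G)\setminus D_v$, and create a live child $v(G,I)$ for each $I\subseteq Q$.
Its formula is $\phi_v$ with $z_j=1$ for $j\in I$ and $z_j=0$ for $j\in Q\setminus I$.
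Note that $D_{v(G,I)}=D_v\cup Q$, as required.
\end{itemize}

Otherwise $\mu_{1/5}(\cB_v)<3/4$, and we call $v$ an \emph{AND node}. Choose a $\kappa$-cover $\cG_v$ of
$\cB_v$. For each $G\in\cG_v$, create one child $v(G)$ with sets $(S_v,T_v\cup G)$. If it is live, its formula is
$\phi_v$ with $z_j=0$ for $j\in G$.

In both cases $|S_v|+|T_v|$ grows by $|G|\ge1$ from parent to child, so the tree is finite.

\smallskip
\emph{Step 2: counting nodes.} Give the root weight $1$. If $v$ has weight $\omega$, give a live child $v(G,I)$ of an OR
node weight $\omega\kappa^{|G|}2^{-|Q|}$, and give any other child created from $G$ weight
$\omega\kappa^{|G|}$. The children of $v$ have total weight at most $\omega/2$. So the whole tree has weight at most $2$.

Consider the path from the root to a node $v$. The sizes of the sets $G$ along it sum to $|S_v|+|T_v|$.
The sets $Q$ along it are pairwise disjoint subsets of $\cl(S_{v'})$, where $v'$ is the last live node on the
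path. By Lemma~\ref{lem:closure}, their sizes sum to at most $2|S_v|$. So $v$ has weight at least
$\kappa^{|S_v|+|T_v|}4^{-|S_v|}\ge\lambda^{|S_v|+|T_v|}$. Therefore
\begin{equation}\label{eq:kraft}
\sum_v\lambda^{|S_v|+|T_v|}\le2 ,
\end{equation}
where the sum is over all nodes, live or dead.

\smallskip
\emph{Step 3: the new formula.} For live $v$ define recursively
\[
\psi_v=\bigvee_{v(G,I)\text{ live}}\Bigl(\psi_{v(G,I)}\wedge\bigwedge_{j\in I}z_j\Bigr)
\qquad\text{or}\qquad
\psi_v=\bigwedge_{v(G)\text{ live}}\Bigl(\psi_{v(G)}\vee\bigvee_{j\in G}z_j\Bigr),
\]
according as $v$ is an OR node or an AND node. An empty OR is $0$ and an empty AND is $1$. Let $\phi^*$ be the
formula $\psi_v$ of the root.

By \eqref{eq:kraft} there are at most $2\lambda^{-2d}$ live nodes. A live child $v(G,I)$ accounts for
$|I|\le2d$ variable leaves, and a live child $v(G)$ for $|G|\le d$. So $\phi^*$ has length at most $4d\lambda^{-2d}=L$.

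\smallskip
\emph{Step 4: exceptional inputs.} Call $U\subseteq[m]$ \emph{bad} if $U\supseteq S_v$ for some dead child $v$
of an OR node. Such a node has $|T_v|\le d<|S_v|$, so
\[
p^{|S_v|}=2^{-|S_v|}\lambda^{2|S_v|}\le2^{-d-1}\lambda^{|S_v|+|T_v|}.
\]
By \eqref{eq:kraft}, a $p$-random $U$ is bad with probability at most $2^{-d}$.

Call $Z\subseteq[w]$ \emph{bad} if $Z\supseteq T_v$ for some dead child $v$ of an AND node. Such a node has
$|S_v|\le d<|T_v|$. By the same calculation, a $p$-random $Z$ is bad with probability at most $2^{-d}$.

\smallskip
\emph{Step 5: correctness.} We prove two statements for every live $v$, by induction from the leaves of the tree.
\begin{enumerate}
\item[(A)] If $U$ is not bad, $S_v\subseteq U$ and $\phi_v(x(U))=1$, then $\psi_v(x(U))=1$.
\item[(B)] If $Z$ is not bad, $T_v\subseteq Z$ and $\phi_v(y(Z))=0$, then $\psi_v(y(Z))=0$.
\end{enumerate}
Applied at the root and combined with Step 4, they prove the lemma.

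For (A), write $x=x(U)$. Suppose that $v$ is an OR node. Then $U\setminus S_v\in\cA_v$, so
$S_v\cup G\subseteq U$ for some $G\in\cG_v$. As $U$ is not bad, the children created from $G$ are live. Take
$I=\{j\in Q:x_j=1\}$. The newly substituted constants agree with $x$, so $\phi_{v(G,I)}(x)=1$. By induction,
the term of $\psi_v$ belonging to $v(G,I)$ is $1$ on $x$.

Suppose instead that $v$ is an AND node, and let $v(G)$ be any live child. If $x_j=1$ for some $j\in G$, then the term of
$v(G)$ is $1$. Otherwise $\phi_{v(G)}(x)=\phi_v(x)=1$, and the term is $1$ by induction. This proves (A).

For (B), write $y=y(Z)$. Suppose that $v$ is an AND node. Since $\phi_v$ does not use the variables indexed by $D_v$, we
have $Z\setminus D_v\in\cB_v$. So $T_v\cup G\subseteq Z$ for some $G\in\cG_v$. As $Z$ is not bad, $v(G)$ is live.
Since $y$ vanishes on $G$, we have $\phi_{v(G)}(y)=0$. By induction, the term of $v(G)$ is $0$ on $y$.

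Suppose instead that $v$ is an OR node, and let $v(G,I)$ be any live child. If $y_j=0$ for some $j\in I$, then the term of
$v(G,I)$ is $0$. Otherwise each newly substituted constant is at most the corresponding coordinate of $y$.
By monotonicity $\phi_{v(G,I)}(y)\le\phi_v(y)=0$, and the term is $0$ by induction. This proves (B).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:mono}(ii)]
We assign to every node of the circuit $g$, in topological order, a monotone formula of length at most $L$.
Variables and constants are assigned themselves. If the inputs of a gate $\circ\in\{\wedge,\vee\}$ have been
assigned $\phi_1$ and $\phi_2$, assign to the gate the formula $(\phi_1\circ\phi_2)^*$ of Lemma~\ref{lem:compress}.
Let $\phi$ be the formula assigned to the output.

With probability at least $1-s2^{-d}$ we have $(\phi_1\circ\phi_2)^*(X)\ge(\phi_1\circ\phi_2)(X)$ at every gate.
In that case $\phi(X)\ge g(X)$, by induction along the circuit. In the same way, $\phi(Y)\le g(Y)$ with probability at least
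$1-s2^{-d}$. Hence
\[
\E g(X)-\E g(Y)\le2s2^{-d}+\E\phi(X)-\E\phi(Y).
\]
Apply Lemma~\ref{lem:formula} to $\phi$, with $S$ and $D$ empty. Since $p\le1/5$,
\[
\E\phi(X)-\E\phi(Y)=\mu_p(\cA)+\mu_p(\cB)-1\le\mu_{1/2}(\cA)+\mu_{1/5}(\cB)-1\le2^{-d}.\qedhere
\]
\end{proof}

\section{Many copies need many negations}\label{sec:neg}

Let $F_M(z^1,\dots,z^M)=h(z^1)\vee\dots\vee h(z^M)$, where $z^1,\dots,z^M$ are disjoint blocks of $w$ variables.

\begin{lemma}\label{lem:neg}
Suppose that $(2s+3)M\le2^d$. If a circuit of size at most $s$ with $t$ NOT gates computes $F_M$, then $t\ge\log M-3$.
\end{lemma}

\begin{proof}
List the NOT gates in topological order. On input $z$, let $b_i(z)$ be the value entering the $i$th NOT gate, and let
$b_{t+1}(z)=F_M(z)$. Put
\[
\Phi(z)=\sum_{i=1}^{t+1}2^{t+1-i}b_i(z)\in\{0,\dots,2^{t+1}-1\}.
\]

We claim that for each $1\le a<2^{t+1}$, the function $\one[\Phi\ge a]$ has a monotone circuit of size at most $s+1$.
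Let $a_1,\dots,a_{t+1}$ be the binary digits of $a$, most significant first. For each $i\le t$, replace the $i$th NOT gate by the
constant $1-a_i$. This leaves a monotone circuit with at most $s-t$ gates. Let $g_i$ be the function now
computed at the node that computed $b_i$.

If $b_j(z)=a_j$ for all $j<i$, then $g_i(z)=b_i(z)$. So the strings $(g_i(z))$ and $(b_i(z))$ agree up to and including
the first position where $(b_i(z))$ differs from $(a_i)$, and everywhere if there is no such position. Hence
$\Phi(z)\ge a$ if and only if $(g_i(z))$ is lexicographically at least $(a_i)$. This condition is computed by $c_1$, where
\[
c_{t+2}=1,\qquad c_i=\begin{cases}g_i\wedge c_{i+1}&\text{if }a_i=1,\\ g_i\vee c_{i+1}&\text{if }a_i=0.\end{cases}
\]
This adds $t+1$ gates and proves the claim. In particular $\Phi=\sum_a\one[\Phi\ge a]$ is monotone.

Let $Y_1,\dots,Y_M$ be copies of $Y$, independent of each other and of $X$. Define
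\[
P_i=(Y_1,\dots,Y_i,0,\dots,0)\quad(0\le i\le M),\qquad P_i^+=(Y_1,\dots,Y_i,X,0,\dots,0)\quad(0\le i<M).
\]
We always have $\Phi(P_i^+)\ge\Phi(P_i)$. By Theorem~\ref{thm:mono}(i) and $h(0)=0$, with probability at least
$1-M2^{-d}\ge1/2$ we have $F_M(P_i)=0$ and $F_M(P_i^+)=1$. In that case the two values of $\Phi$ have different parities. So
\[
\E\Phi(P_i^+)\ge\E\Phi(P_i)+\tfrac12 .
\]
Next, condition on $Y_1,\dots,Y_i$ and apply Theorem~\ref{thm:mono}(ii) to each function $\one[\Phi\ge a]$, viewed as a
function of block $i+1$. Summing over $a$ gives
\[
\E\Phi(P_{i+1})\ge\E\Phi(P_i^+)-2^{t+1}(2s+3)2^{-d}\ge\E\Phi(P_i^+)-2^{t+1}/M .
\]
Adding these inequalities over $0\le i<M$, we get
\[
2^{t+1}\ge\E\Phi(P_M)-\E\Phi(P_0)\ge M/2-2^{t+1}.
\]
Thus $M\le2^{t+3}$.
\end{proof}

\section{Packing the copies into CLIQUE}\label{sec:pack}

A matching in a graph is \emph{induced} if the graph has no other edge between its vertices. The following
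construction is due to Alon, Moitra and Sudakov \cite[Section 2.2]{AMS13}. We include the proof for our parameters.

\begin{lemma}\label{lem:RS}
For some $b\le(2w)^{18}$ there is a bipartite graph $H$, with $b$ vertices on each side, whose edge set is a
disjoint union of $R\ge b^2/(4w)$ induced matchings of size $w$.
\end{lemma}

\begin{proof}
Let $a=\lceil\log w\rceil$, $\ell=6a$ and $b=8^\ell$. At most $2^{0.82\ell}$ binary words of length $\ell$ have weight
less than $\ell/4$, and $2^a2^{0.82\ell}<2^\ell$. Choosing basis vectors greedily therefore gives a linear code
$\mathcal C\subseteq\mathbb F_2^\ell$ of dimension $a$ and minimum distance at least $\ell/4$.

Let both sides be copies of $[8]^\ell$. Let $H_0$ consist of the pairs $(\alpha,\beta)$ that agree in fewer than $\ell/4$
coordinates. A random pair agrees in $\ell/8$ coordinates on average, so $|H_0|\ge b^2/2$.

For $c\in\mathcal C$, let $(\alpha^c,\beta^c)$ be obtained from $(\alpha,\beta)$ by swapping $\alpha_i$ and $\beta_i$
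whenever $c_i=1$. This is an action of the group $\mathcal C$ on $H_0$. If $c\ne c'$, then $\alpha^c$ and $\beta^{c'}$
agree wherever $c$ and $c'$ differ. So for $(\alpha,\beta)\in H_0$ we have $(\alpha^c,\beta^{c'})\in H_0$ if and only if $c=c'$.
It follows that each orbit is an induced matching with $2^a$ edges. As $w\le2^a<2w$, there are at least $b^2/(4w)$
orbits. Keep $w$ edges from each to obtain $H$.
\end{proof}

\begin{lemma}\label{lem:pack}
Suppose that $\min\{k,n-k\}\ge w^{60}$. Then for some $M$ with $(n-k)^2/(256w)\le M\le n^2$, the function $F_M$ is
obtained from $\clique(n,k)$ by fixing some variables to constants.
\end{lemma}

\begin{proof}
Take $H,b,R$ from Lemma~\ref{lem:RS}. For $\nu\in[R]$, write the edges of the $\nu$th matching as
$(\alpha_{\nu,j},\beta_{\nu,j})$, $j\in[w]$. Put $q=\lfloor(n-k)/(4b)\rfloor\ge(n-k)/(8b)$. We use one block of variables
$z^{a,a',\nu}\in\{0,1\}^w$ for each $a,a'\in[q]$ and $\nu\in[R]$. So $M=q^2R$, which lies in the stated range because
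$b^2/(4w)\le R\le b^2$.

Define a graph $\Gamma$ with the following vertices:
\begin{itemize}
\item \emph{left} vertices $A(a,\alpha)$, for $a\in[q]$ and $\alpha$ on the left side of $H$;
\item \emph{right} vertices $B(a',\beta)$, for $a'\in[q]$ and $\beta$ on the right side of $H$;
\item for each $\nu\in[R]$, a set $\Sigma_\nu$ of $2b$ \emph{selectors};
\item \emph{index} vertices $i\in[m]$;
\item \emph{substitutes} $(\nu,j,i)$, for $\nu\in[R]$, $j\in[w]$ and $i\in E_j$.
\end{itemize}
There are $2qb\le(n-k)/2$ left and right vertices, and at most $2b^3+m+5wb^2\le w^{60}/2$ others. So $\Gamma$ has at
most $n-k$ vertices. All pairs of distinct vertices are adjacent, with the following exceptions.
\begin{enumerate}
\item Left vertices with different $a$ are nonadjacent. Right vertices with different $a'$ are nonadjacent.
\item $A(a,\alpha_{\nu,j})$ and $B(a',\beta_{\nu,j})$ are adjacent if and only if $z^{a,a',\nu}_j=1$.
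\item A selector in $\Sigma_\nu$ is nonadjacent to all selectors and substitutes with a different value of $\nu$. It is also
nonadjacent to every $A(a,\alpha)$ and $B(a',\beta)$ for which $\alpha$, respectively $\beta$, is not a vertex of the $\nu$th matching.
\item Two substitutes with the same $j$ are nonadjacent. The substitute $(\nu,j,i)$ is nonadjacent to the index vertex $i$
and to all vertices $B(a',\beta_{\nu,j})$.
\end{enumerate}
The matchings are edge-disjoint, so rule (2) assigns distinct variables to distinct pairs. Put $k_0=2b+2w+u$. We claim
that $\Gamma$ has a $k_0$-clique if and only if $F_M=1$.

Suppose that $x(U)\le z^{a,a',\nu}$ with $|U|\ge u$. Take $\Sigma_\nu$, the index vertices in $U$, and the $w$ vertices
$A(a,\alpha_{\nu,j})$. For each $j$, add $B(a',\beta_{\nu,j})$ if $E_j\subseteq U$, and otherwise add one substitute $(\nu,j,i)$
with $i\in E_j\setminus U$. Since the matching is induced, rule (2) affects only the pairs with the same $j$, and for those
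pairs the variable is $1$. So these vertices form a clique of size at least $k_0$.

Conversely, consider a clique of size $k_0$. It has at most $b$ left vertices, $b$ right vertices, $w$ substitutes and $m\le w$
index vertices. So it contains a selector, say in $\Sigma_\nu$. Choose $a$ and $a'$ so that all its left vertices have first
coordinate $a$ and all its right vertices have first coordinate $a'$. Let $U$ be its set of index vertices. By rule (3),
the rest of the clique lies in $\Sigma_\nu$ and the $w$ groups
\[
\{A(a,\alpha_{\nu,j}),\,B(a',\beta_{\nu,j})\}\cup\{(\nu,j,i):i\in E_j\},\qquad j\in[w].
\]
By rule (4), it has at most two vertices in each group. Let
\[
J=\{j:E_j\subseteq U,\ z^{a,a',\nu}_j=0\}.
\]
By rules (2) and (4), it has at most one vertex in each group with $j\in J$. Hence $k_0\le2b+|U|+2w-|J|$, that is,
$|U|-|J|\ge u$. Delete from $U$ one element of $E_j$ for each $j\in J$. The resulting set $U'$ has $|U'|\ge u$ and
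$x(U')\le z^{a,a',\nu}$. So $F_M=1$, which proves the claim.

Finally, $2\le k_0\le w^{60}\le k$. Add isolated vertices to $\Gamma$ until it has $n-k+k_0$ vertices. Then add $k-k_0$
vertices adjacent to all other vertices. The resulting $n$-vertex graph has a $k$-clique if and only if $F_M=1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Put $w=\lceil2^{27}\log s\,(\log\log s)^{25}\rceil$. If $C$ is large enough, then $w$ is sufficiently large
for the preceding results, and $w\le(\log s)^2$. Hence
\[
d\ge\frac{w}{(2\log\log s)^{25}}\ge4\log s\qquad\text{and}\qquad w^{60}\le(\log s)^{120}\le\min\{k,n-k\}.
\]
Suppose that a circuit of size at most $s$ with $t$ NOT gates computes $\clique(n,k)$. By Lemma~\ref{lem:pack}, fixing some
of its inputs gives a circuit for $F_M$, where $(n-k)^2/(256w)\le M\le n^2$. Since $(2s+3)M\le s^4\le2^d$,
Lemma~\ref{lem:neg} gives
\[
t\ge2\log(n-k)-\log w-11\ge2\log(n-k)-\log\log s-25\log\log\log s-39 .
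\]
The remaining statements follow by taking $s=n^a$ with $a\ge1$ and $n$ large.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:mono}]
By Theorem~\ref{thm:mono}, a monotone circuit of size $s$ for $h$ satisfies $(2s+1)2^{-d}\ge1-2^{1-d}$. So $s\ge2^{d-1}-2$.

For CLIQUE, put $w=\lfloor n/16\rfloor$ and use a single block of the construction above, without selectors.
The vertices are $A_j$ and $B_j$ for $j\in[w]$, the index vertices $i\in[m]$, and the substitutes $(j,i)$ for $i\in E_j$.
The pair $A_jB_j$ is an edge if and only if $z_j=1$. The substitute $(j,i)$ is nonadjacent to $i$, to $B_j$, and to
the other substitutes with the same $j$. All other pairs are edges. By the counting in the proof of Lemma~\ref{lem:pack},
this graph has a clique of size $2w+u$ if and only if $h(z)=1$. It has at most $8w\le n/2$ vertices, and
$2w+u\le\lfloor n/2\rfloor$. Padding as before shows that $h$ is a restriction of $\clique(n,\lfloor n/2\rfloor)$.

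For the second statement, encode the data $(m,u,E_1,\dots,E_w)$ by a string $c$ of length $\ell=O(w\log w)$. Write $h_c$
for the independent set function defined by a valid encoding $c$. Introduce variables $v_{i,0},v_{i,1}$ for $i\in[\ell]$. Let $f(z,v)=1$
if there is a valid encoding $c$ with $h_c(z)=1$ and $v_{i,c_i}=1$ for all $i$. This function is monotone, is in NP, and has
$w+2\ell=O(w\log w)$ variables. Fixing $v$ suitably turns it into $h$. Given $N$, take the largest $w$ with $w+2\ell\le N$
and ignore the spare variables. Then $d=\Omega(N/\log^{26}N)$.
\end{proof}

\subsection*{The remaining gap}
A gap of $(1+o(1))\log\log n$ remains between Theorem~\ref{thm:main} and Fischer's bound, and we do not know whether
the term $\log\log n$ can be removed. A better choice of $h$ would not remove it. Every monotone function of $w$
variables has a monotone circuit of size $O(2^w)$. So a block that is hard for size $s$ has at least $\log s-O(1)$ variables,
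and only $O(n^2/\log s)$ disjoint blocks fit among the edges. A monotone lower bound of $2^{\Omega(N)}$ for a function in NP
also remains open. We have not optimised the constant $25$.

\end{document}
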